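\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dVol}{\operatorname{dVol}}
\newcommand{\degexp}{\deg_{\exp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\numberwithin{equation}{section}

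\title[Expanding Ricci solitons and cones over $S^2\times S^1$]{Expanding Ricci solitons asymptotic to \\ non-symmetric cones over $S^2\times S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ricci solitons, expander degree, linear stability, warped products}
\subjclass[2020]{53C25, 53E20}

\begin{document}

\begin{abstract}
We prove that every cone with nonnegative scalar curvature whose link is diffeomorphic to $S^2\times S^1$ is the asymptotic cone of a gradient expanding Ricci soliton on $\R^3\times S^1$. More precisely, the expander degree of $D^3\times S^1$ and of two of its quotients equals one, which answers a question of Bamler-Chen. In all dimensions, we also show that the warped product solitons of Nienhaus-Wink with Ricci flat factors are determined by their asymptotic cones.
\end{abstract}

\maketitle

\section*{Introduction}

In dimension four the Ricci flow can form singularities that are modeled on cones, \cite{FIK}. An expanding Ricci soliton asymptotic to such a cone is a candidate for restarting the flow, cf.\ \cite{GS}. With this application in mind, Bamler-Chen \cite[Question 1.1]{BC} asked whether every $4$-dimensional cone with nonnegative scalar curvature is the asymptotic cone of a gradient expanding soliton with nonnegative scalar curvature.

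An orientable link of such a cone is a connected sum of spherical space forms and copies of $S^2\times S^1$. Bamler-Chen settled the case of spherical space forms, allowing for orbifold singularities. To this end they associated to suitable compact orbifolds $X$ an integer $\degexp(X)$, the expander degree, which is a signed count of the solitons on the interior of $X$ with a given asymptotic cone. For the remaining prime link $S^2\times S^1$, Nienhaus-Wink \cite[Theorem A]{NW} realized the two-parameter family of cones over products of round spheres.

In this paper we remove the symmetry assumption. Let $S^1=\R/2\pi\Z$ and set
\begin{align*}
X_0=D^3\times S^1, \quad X_\pm=X_0/\tau_\pm, \quad \text{where } \ \tau_+(x,\theta)=(-x,\theta+\pi), \ \ \tau_-(x,\theta)=(-x,-\theta).
\end{align*}
Thus $X_+$ is the non-orientable $D^3$-bundle over the circle, and $X_-$ is the boundary connected sum of two copies of $D^4/\Z_2$, with boundary $\RP^3\#\RP^3$.

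\begin{maintheorem}\label{ThmMain}
Let $X$ be one of $X_0$, $X_+$, $X_-$.
\begin{enumerate}
\item Let $g_\Sigma$ be any smooth metric on $\partial X$ such that the cone $dr^2+r^2g_\Sigma$ has nonnegative scalar curvature. Then the interior of $X$ carries a complete gradient expanding Ricci soliton with nonnegative scalar curvature which is asymptotic to this cone.
\item The expander degree is $\degexp(X)=1$.
\end{enumerate}
\end{maintheorem}

Part (b) answers \cite[Question 1.15]{BC}. Together with \cite{BC}, part (a) answers \cite[Question 1.1]{BC} for all orientable prime links and for $\RP^3\#\RP^3$.

The degree is computed at cones whose link has a short circle factor. For these we also obtain uniqueness, again without assuming any symmetry of the soliton. Consider
\begin{align}\tag{$*$}\label{Cones}
\gamma_b=dr^2+r^2\left(g_S+b^2e^{2w_0}d\theta^2\right), \quad b>0,
\end{align}
where $g_S$ is a metric on $S^2$ with Gauss curvature $K$ and $w_0\in C^\infty(S^2)$. We call these cones \emph{admissible} if they have nonnegative scalar curvature and $2K>3+|dw_0|^2$. Both conditions are independent of $b$. If $w_0=0$, they just say that $K\geq3$.

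\begin{maintheorem}\label{ThmThin}
If the cones $\gamma_b$ are admissible and $b$ is sufficiently small, then there is exactly one gradient expanding Ricci soliton with nonnegative scalar curvature on $\R^3\times S^1$ which is asymptotic to $\gamma_b$. It is a warped product with fiber $S^1$ and it is strictly linearly stable.
\end{maintheorem}

Uniqueness is meant in the sense of section \ref{SectionDegree}. As an ingredient we strengthen the existence statement \cite[Theorem A (c)]{NW} in all dimensions.

\begin{maintheorem}\label{ThmODE}
Let $d\geq2$, let $g_1$ be the unit round metric on $S^d$ and let $(M_i,g_i)$ be Ricci flat for $i=2,\ldots,\ell$. For all $\sigma_1,\ldots,\sigma_\ell>0$, exactly one of the warped product solitons on $\R^{d+1}\times M_2\times\ldots\times M_\ell$ constructed in \cite{NW} has asymptotic link metric $\sum_i\sigma_i^{-2}g_i$.
\end{maintheorem}

The work closest to Theorem \ref{ThmMain} is due to Rajan \cite{Raj}, see also \cite{RajThesis}. He defined a degree that counts only $SO(3)\times SO(2)$-invariant solitons and showed that it is one for $D^3\times S^1$ and zero for $S^2\times D^2$. This count concerns product cones and does not see solitons with less symmetry. The solitons of \cite{NW} extend the families of Dancer-Wang \cite{DW} and Buzano-Dancer-Gallaugher-Wang \cite{BDGW}. For factors of positive curvature the analogue of Theorem \ref{ThmODE} fails by the examples of Angenent-Knopf \cite{AK}.

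Without symmetry, existence is known for positively curved cones by Schulze-Simon \cite{SS} and Deruelle \cite{Der16}, and for K\"ahler cones with a smooth canonical model, see \cite{CDS}. Bamler-Chen-Conlon \cite{BCC} obtained further examples by deforming K\"ahler solitons. No cone over $S^2\times S^1$ has nonnegative curvature.

We do not settle \cite[Question 1.1]{BC} in full. Our method needs a finite cover of the link to be $S^2\times S^1$, and it says nothing about other connected sums, cf.\ \cite[Conjecture 1.17]{BC}. The sign of the scalar curvature is needed for the compactness theorem of \cite{BC}, so Theorem \ref{ThmMain} does not include the product cones of negative scalar curvature that are realized in \cite{NW}. We also do not know if Theorem \ref{ThmThin} holds for all $b$. \vspace{2mm}

\textit{Strategy of the proof and structure of the paper.} Section \ref{SectionDegree} recalls the results of \cite{BC} that we use, and section \ref{SectionODE} proves Theorem \ref{ThmODE} by an ODE comparison.

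The main idea is to shrink the circle and to unwrap it at the same time. A soliton asymptotic to $\gamma_{1/n}$ has an $n$-fold cover which is asymptotic to the fixed cone $\gamma_1$. As $n\to\infty$, the covers subconverge and the deck groups converge to a circle action. In section \ref{SectionCircle} we show that the limit is a warped product over a $3$-manifold, that is, a soliton of List's extended Ricci flow \cite{List}.

In section \ref{SectionStability} we prove that every such warped product is strictly stable with respect to invariant variations. This uses an inequality of Anderson-Chow \cite{AC}, which Brendle \cite{Bre} used to prove rotational symmetry of steady solitons. For related arguments on positively curved expanders see Chodosh \cite{Cho} and Deruelle \cite{Der15}. Our solitons have curvatures of both signs. The new point is that a second positive function, built from the gradient of the warping function, absorbs the additional terms.

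In section \ref{SectionProofs} we deduce that for small $b$ all solitons asymptotic to $\gamma_b$ are strictly stable. Hence there are no cancellations in the degree, and the solitons of \cite{NW} show that it is positive. Theorem \ref{ThmODE} then gives its exact value.

\section{The expander degree}\label{SectionDegree}

We normalize gradient expanding Ricci solitons $(M,g,u)$ by
\begin{align}\label{Soliton}
\Ric+\Hess u+\tfrac12g=0.
\end{align}
In dimension four, $\Delta u=-R-2$, where $R$ is the scalar curvature. Set $\Delta_u=\Delta-\nabla_{\nabla u}$ and $d\mu=e^{-u}\dVol$. For a symmetric $2$-tensor $h$ let $\Rm(h,h)=\sum R_{ikjl}h_{ij}h_{kl}$, where $R_{ijij}$ is a sectional curvature. The quadratic form of $-L$, where $L=\Delta_u+2\Rm$, is
\begin{align*}
Q(h)=\int\left(|\nabla h|^2-2\Rm(h,h)\right)d\mu.
\end{align*}
It is defined on the space $H^1_u$ of tensors with $h,\nabla h\in L^2(\mu)$, in which smooth compactly supported tensors are dense. The soliton is \emph{strictly stable} if $Q(h)\geq c\int|h|^2d\mu$ for some $c>0$ and all $h\in H^1_u$.

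Let $X$ be one of $X_0,X_\pm$ and let $M$ be its interior. The topological hypotheses of \cite{BC} are satisfied, since $\partial X$ admits positive scalar curvature and the cover $X_0$ has $H_2=0$ and $H_1=\Z$. We identify the interior of $X_0$ with $\R^3\times S^1$ and use $r=|x|$ to identify the end of $M$ with $(1,\infty)\times\partial X$.

For a smooth cone $\gamma$ over $\partial X$ with nonnegative scalar curvature, consider the complete solutions $(g,u)$ of \eqref{Soliton} on $M$ with $R\geq0$ such that, for some $r_0$ and all $k\geq0$,
\begin{align}\label{Gauge}
\nabla u=-\tfrac r2\,\partial_r \ \text{ and } \ |(\nabla^\gamma)^k(g-\gamma)|_\gamma\leq C_kr^{-2-k} \ \text{ on } \{r>r_0\}.
\end{align}
Let $\M(X,\gamma)$ be the set of these solutions modulo diffeomorphisms that are the identity near infinity and modulo additive constants in $u$. The definition in \cite{BC} only asks for finite regularity and for $r^k|(\nabla^\gamma)^k(g-\gamma)|_\gamma\to0$ when $k\leq2$. For smooth $\gamma$ it gives the same set by \cite[Lemmas 2.9 and 3.15]{BC}.

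\begin{theorem}[Bamler-Chen]\label{ThmBC}
\begin{enumerate}
\item Suppose that the links of $\gamma_j$ converge smoothly to the link of $\gamma$, and let $p_j\in\M(X,\gamma_j)$. After passing to a subsequence, the $p_j$ have representatives which satisfy \eqref{Gauge} with $r_0,C_0,C_1,C_2$ independent of $j$ and which converge in $C^2_{\mathrm{loc}}$ to a representative of an element of $\M(X,\gamma)$.
\item There is an integer $\degexp(X)$ with the following property. If $\gamma$ is such that $L$ has trivial kernel in $H^1_u$ for every $p\in\M(X,\gamma)$, then $\M(X,\gamma)$ is finite and
\begin{align*}
\degexp(X)=\sum_{p\in\M(X,\gamma)}(-1)^{\ind(p)},
\end{align*}
where $\ind(p)$ is the number of negative eigenvalues of $-L$. In particular, if $\degexp(X)\neq0$, then $\M(X,\gamma)$ is non-empty for every $\gamma$.
\end{enumerate}
\end{theorem}

Part (a) is the properness assertion of \cite[Theorem 1.4]{BC}; see \cite[Sections 3 and 4]{BC} for the topology and the uniform estimates. Part (b) is \cite[Theorem 1.9]{BC}; see \cite[Section 5]{BC} for the spectral theory.

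\begin{remark}\label{RemExtension}
We say that an isometry $\varphi$ of the link \emph{extends} to $(M,g)$ if there is an isometry of $g$ which equals $(r,y)\mapsto(r,\varphi(y))$ for large $r$. The extension is unique. It preserves $\nabla u$, because the difference of $\nabla u$ and its pullback is parallel and vanishes near infinity. As $u$ attains its maximum, it also preserves $u$. Since it commutes with the flow of $\nabla u$, it has the above form on all of $\{r>r_0\}$. If all elements of a compact Lie group extend, then the extensions form a smooth action, because an isometry depends continuously on its $1$-jet at a point.
\end{remark}

We will use the following standard Hardy inequality, valid on any weighted manifold.

\begin{lemma}\label{LemHardy}
If $U$ is a positive smooth function and $A$ is a compactly supported tensor, then
\begin{align*}
\int|\nabla A|^2d\mu\geq-\int\frac{\Delta_uU}{U}\,|A|^2d\mu.
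\end{align*}
\end{lemma}
\begin{proof}
Expand $0\leq\int|\nabla A-d\log U\otimes A|^2d\mu$ and integrate the mixed term by parts.
\end{proof}

\section{Uniqueness of multiple warped product solitons}\label{SectionODE}

In the setting of Theorem \ref{ThmODE}, let $m=\sum_{i\geq2}\dim M_i$. Consider $g=dt^2+\sum_if_i^2(t)g_i$ and $u=u(t)$, closing up smoothly at $t=0$ with
\begin{align*}
f_1(0)=0, \quad f_i(0)=\bar f_i>0 \ \text{ for } i\geq2, \quad u(0)=0, \quad (d+1)\ddot u(0)=C<0.
\end{align*}
Set $\xi=-\dot u+d\,\dot f_1/f_1+\sum_{i\geq2}\dim(M_i)\dot f_i/f_i$. We use the following results of \cite{NW}.
\begin{itemize}
\item[(i)] Each $(\bar f_2,\ldots,\bar f_\ell,C)$ determines a complete soliton, with $\dot f_i>0$ and $\dot u<0$ for $t>0$, see \cite[Section 1 and Remark 4.2]{NW} and also \cite[Theorem 5.1]{Raj}.
\item[(ii)] As $t\to\infty$ we have $\dot f_i\to\sigma_i^{-1}\in(0,\infty)$, $\xi/t\to\frac12$ and $\xi\dot f_i/f_i=\frac12+O(t^{-2})$, see \cite[Section 3 and Lemma 4.6]{NW}.
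\item[(iii)] All $\sigma_1,\ldots,\sigma_\ell>0$ occur, and $R>0$ if the asymptotic cone has positive scalar curvature, see \cite[Theorem A (c) and Proposition 4.7]{NW}.
\end{itemize}

The functions $\dot f_i/f_i$, $i\geq2$, vanish at $t=0$ and solve $\dot y=\frac12-\xi y$. As $\xi>0$, they all equal the same function $y$. With $x=\dot f_1/f_1$ and $\kappa=(d-1)f_1^{-2}+\frac12$, the soliton equations are
\begin{align}\label{ODEt}
\dot x=\kappa-\xi x, \quad \dot y=\tfrac12-\xi y, \quad \dot\xi=\tfrac12-dx^2-my^2.
\end{align}
Their solution depends only on $C$. We use $\rho=\log f_1\in\R$ as the independent variable and denote $\frac{d}{d\rho}$ by a prime. With $z=y/x$ and $s=e^{-2\rho}$ we have $\kappa=(d-1)s+\frac12$ and
\begin{align}\label{ODErho}
x'=\frac\kappa x-\xi, \quad z'=\frac{\frac12-\kappa z}{x^2}, \quad \xi'=\frac1{2x}-(d+mz^2)x.
\end{align}
Moreover, $\dot u<0$ says that $\xi>(d+mz)x$. If $f_1=t+ct^3+O(t^5)$, then \eqref{ODEt} gives $y=\frac t{2(d+1)}+O(t^3)$ and $6dc=\frac12+\frac{C-m/2}{d+1}$. Thus $c$ is strictly increasing in $C$, and as $\rho\to-\infty$,
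\begin{align}\label{Expansion}
\begin{split}
x&=e^{-\rho}+3ce^\rho+O(e^{3\rho}), \qquad z=\tfrac{1}{2(d+1)}e^{2\rho}+O(e^{4\rho}), \\
\xi&=de^{-\rho}+\left(\tfrac12-3dc\right)e^\rho+O(e^{3\rho}).
\end{split}
\end{align}

We repeatedly use the following observation: if $\phi\to0$ as $\rho\to-\infty$ and $\phi'\geq-a\phi$ for some function $a\geq0$, then $\phi\geq0$.

\begin{lemma}\label{LemZ}
We have $0\leq\frac12-\kappa z\leq\frac14\left(\kappa+\frac12\right)$. In particular, $z\leq1$.
\end{lemma}
\begin{proof}
Since $\kappa$ is decreasing, the observation applies to $\phi=\frac1{2\kappa}-z$ with $a=\kappa/x^2$. This is the lower bound.

Next, $(x^2)'\leq2\kappa-2dx^2$, and $s+\frac1{2d}$ solves the corresponding equation. The observation applied to $e^{2d\rho}(s+\frac1{2d}-x^2)$ gives $x^2\leq s+\frac1{2d}\leq s+\frac14$. The function $z_0=\frac1{2(d+1)s+2}$ satisfies $z_0'\leq2z_0$ and $\frac12-\kappa z_0=(2s+\frac12)z_0$. Hence $x^2z_0'\leq\frac12-\kappa z_0$, and the observation gives $z\geq z_0$. Therefore
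\begin{align*}
4\left(\tfrac12-\kappa z\right)\leq\frac{4s+1}{(d+1)s+1}\leq1+(d-1)s=\kappa+\tfrac12,
\end{align*}
where the second inequality uses $d\geq2$.
\end{proof}

\begin{proposition}\label{PropMonotone}
$\sigma_1$ is a strictly decreasing function of $C$.
\end{proposition}
\begin{proof}
Let $C<\tilde C<0$ and mark the second solution with a tilde. As functions of $\rho$, set
\begin{align*}
A=\tilde x-x, \quad B=x(z-\tilde z), \quad D=\xi-\tilde\xi, \quad E=\frac A{x\tilde x}, \quad W=D-A-2B.
\end{align*}
By \eqref{Expansion}, $A$ and $W$ are positive near $-\infty$. Let $(-\infty,\rho_0)$ be the maximal such interval on which $A>0$. Since
\begin{align*}
(z-\tilde z)'=-\frac\kappa{x^2}(z-\tilde z)+\left(\tfrac12-\kappa\tilde z\right)\left(x^{-2}-\tilde x^{-2}\right),
\end{align*}
we have $B\geq0$ on this interval. There \eqref{ODErho} and lemma \ref{LemZ} give
\begin{align*}
A'&=D-\kappa E,\\
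B'&=-\frac\xi xB+\left(\tfrac12-\kappa\tilde z\right)\frac{x+\tilde x}{\tilde x}E\leq-\frac\xi xB+\tfrac12\left(\kappa+\tfrac12\right)E,\\
D'&=(d+m\tilde z^2)A+\tfrac12E-m(z+\tilde z)B\geq dA+\tfrac12E-2mzB.
\end{align*}
Using $\xi/x>d+mz$ we find $W'\geq d(A+2B)-D\geq-W$. Thus $e^\rho W$ is positive and non-decreasing. If $\rho_0$ were finite, then $A'(\rho_0)=D(\rho_0)\geq W(\rho_0)>0$, which is impossible. Hence $A>0$, $B\geq0$ and $D>A+2B$ on $\R$.

Now let $\rho\to\infty$. By (ii), $e^\rho x\to\sigma_1^{-1}$ and $e^{-\rho}\xi\to\sigma_1/2$. So $\frac\kappa{x\tilde x}$ and $\frac\xi x$ are comparable to $e^{2\rho}$. From $D'\geq-2mB\geq-mD$ we obtain
\begin{align*}
\left(\frac AD\right)'\leq1-\left(\frac\kappa{x\tilde x}-m\right)\frac AD, \qquad \left(\frac BD\right)'\leq\tfrac12\left(\kappa+\tfrac12\right)\frac ED-\left(\frac\xi x-m\right)\frac BD.
\end{align*}
Comparison with a large multiple of $e^{-2\rho}$ shows first that $A/D=O(e^{-2\rho})$, so that $E/D$ is bounded, and then that $B/D=O(e^{-2\rho})$. It follows that
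\begin{align*}
(A+D)'\geq D-(d-1)sE-2mB\geq\left(1-O(e^{-2\rho})\right)(A+D).
\end{align*}
Thus $e^{-\rho}(A+D)$ stays bounded away from zero. Its limit is $\frac12(\sigma_1-\tilde\sigma_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmODE}]
Existence is (iii). By proposition \ref{PropMonotone}, $\sigma_1$ determines $C$. For $i\geq2$ the function $f_i/\bar f_i$ depends only on $C$, so $\sigma_i$ then determines $\bar f_i$.
\end{proof}

\begin{remark}\label{RemNW}
For $d=2$, $\ell=2$, $M_2=S^1$ and $\sigma_1>\sqrt3$, these solitons define elements of $\M(X_0,\gamma)$, where $\gamma$ is the asymptotic cone. Indeed, $R>0$ by (iii). By \eqref{ODEt} and (ii) we have $|\Rm|=O(t^{-2})$, and Shi's local estimates give $|\nabla\Rm|=O(t^{-2})$. For large $t$ let $r(t)>0$ solve $\dot u\dot r=-r/2$, so that $\nabla u=-\frac r2\partial_r$. By \eqref{Soliton}, applying $r\partial_r$ to $\log(f_i/r)$ and to $\log(dt/dr)$ gives twice the corresponding eigenvalues of $\Ric$. Hence we may normalize $r$ by $r/t\to1$, and then $r^k|(\nabla^\gamma)^k(g-\gamma)|_\gamma\to0$ for $k\leq2$.
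\end{remark}

\section{Solitons with circle symmetry}\label{SectionCircle}

In this section and the next, $\gamma_b$ is an admissible cone as in \eqref{Cones} and $(g,u)$ represents an element of $\M(X_0,\gamma_b)$. We assume that it is \emph{circle invariant}, by which we mean that all rotations of $\theta$ extend in the sense of remark \ref{RemExtension}.

\begin{proposition}\label{PropStatic}
There is an equivariant diffeomorphism $M\cong N\times S^1$ under which $g=\bar g+e^{2w}d\theta^2$, where $\bar g$ is a metric on the $3$-manifold $N$ and $w,u$ are functions on $N$.
\end{proposition}
\begin{proof}
All orbits, parametrized by $S^1$, are homotopic to an orbit in the end and hence generate $\pi_1(M)=\Z$. Thus the action is free and $N=M/S^1$ is simply connected. Let $V$ be the generator and write $g=\bar g+e^{2w}\eta^2$, where $\eta=e^{-2w}V^\flat$ is a connection form. It suffices to show that $d\eta=0$. We use a weighted version of the twist potential of general relativity, cf.\ \cite{Ger}. Set
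\begin{align*}
\omega=*(V^\flat\wedge dV^\flat)=e^{4w}*(\eta\wedge d\eta).
\end{align*}
As $V$ is Killing and preserves $u$, we have $\delta dV^\flat=2\Ric(V,\cdot)$ and $\iota_{\nabla u}dV^\flat=2\Hess u(V,\cdot)$. Hence $\delta(e^{-u}dV^\flat)=-e^{-u}V^\flat$. So $d(e^{-u}*dV^\flat)$ is a multiple of $*V^\flat$ and is annihilated by $\iota_V$. Since $\iota_V*dV^\flat=\pm\omega$, Cartan's formula shows that $e^{-u}\omega$ is closed. It is pulled back from $N$, so $e^{-u}\omega=d\psi$ for an invariant function $\psi$. Moreover, $\eta\wedge d\eta$ is closed because $\dim N=3$. This says that
\begin{align*}
P\psi=0, \ \text{ where } P=\Delta+\nabla_{\nabla(u-4w)}.
\end{align*}

The form $V^\flat\wedge dV^\flat$ vanishes for the cone $\gamma_b$. Thus \eqref{Gauge} gives $|\omega|=O(r^{-1})$, as well as $\partial_ru=-\frac r2+O(r^{-1})$ and $r\partial_rw\to1$. Integration along rays yields $\psi=O(r^{-2}e^{-u})$. The function $\Phi=r^{-1}e^{-u}$ satisfies
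\begin{align*}
\frac{P\Phi}\Phi=-\Delta u-\Delta\log r+\langle\nabla u+\nabla\log r,\nabla\log r+4\nabla w\rangle\to2-\tfrac12-2=-\tfrac12
\end{align*}
as $r\to\infty$. Choose $r_1$ such that $P\Phi<0$ for $r\geq r_1$. For $\epsilon>0$ the function $\psi-\epsilon\Phi$ tends to $-\infty$ and has no local maximum in $\{r>r_1\}$. Letting $\epsilon\to0$ we get $\psi\leq\max_{\{r=r_1\}}\psi$ on $\{r\geq r_1\}$. Hence $\psi$ attains its maximum on $M$ and is constant by the strong maximum principle. Therefore $\omega=0$ and $d\eta=0$.
\end{proof}

We denote quantities of $\bar g$ with a bar and set
\begin{align*}
\bar u=u-w, \quad q=|dw|^2, \quad T=\overline{\Ric}-dw\otimes dw, \quad S=\tr T.
\end{align*}
Then $d\mu=e^{-\bar u}\dVol_{\bar g}d\theta$, and $\Delta_u=\bar\Delta-\bar\nabla_{\nabla\bar u}$ on functions on $N$. With $e_4=e^{-w}\partial_\theta$ and indices $i,j,k,l\leq3$, the curvature of $g$ is
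\begin{align}\label{WarpedCurvature}
R_{ijkl}=\bar R_{ijkl}, \quad R_{ijk4}=0, \quad R_{i4j4}=-\bar\nabla_i\bar\nabla_jw-\bar\nabla_iw\bar\nabla_jw.
\end{align}
Thus \eqref{Soliton} is equivalent to
\begin{align}\label{Reduced}
\Delta_uw=\tfrac12, \qquad T+\bar\nabla^2\bar u+\tfrac12\bar g=0.
\end{align}
The identities in the next lemma are the soliton versions of evolution equations in \cite{List}.

\begin{lemma}\label{LemPositive}
The functions $v=\frac12-q$ and $S$ are positive and satisfy
\begin{align*}
-\Delta_uv=2|\bar\nabla^2w|^2-2qv, \qquad -\Delta_uS=S+2|T|^2+2(\bar\Delta w)^2.
\end{align*}
\end{lemma}
\begin{proof}
The first identity is the weighted Bochner formula for $w$, because $\Delta_uw$ is constant and $\overline{\Ric}+\bar\nabla^2\bar u=dw\otimes dw-\frac12\bar g$.

The Bianchi identity gives $\Div T=\frac12dS-(\bar\Delta w)dw$, while the divergence of the second equation in \eqref{Reduced} gives $\Div T=dS-\overline{\Ric}(\nabla\bar u,\cdot)$. Hence $\frac12dS=T(\nabla\bar u,\cdot)-\frac12dw$. Another divergence yields
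\begin{align*}
\tfrac12\bar\Delta S=\tfrac12\langle dS,d\bar u\rangle-\bar\Delta w\left(\langle dw,d\bar u\rangle+\tfrac12\right)-|T|^2-\tfrac12S.
\end{align*}
This is the second identity, as $\langle dw,d\bar u\rangle+\frac12=\bar\Delta w$.

By \eqref{Gauge}, as $r\to\infty$ we have $v\to\frac12$ and $r^2S\to2K-3-|dw_0|^2>0$. At a negative minimum of $v$ we would have $q>0$ and $\Delta_uv\leq2qv<0$. Hence $v\geq0$, and $v>0$ by the strong maximum principle.

If $S$ is negative somewhere, then $Se^{-u}$ attains a negative minimum $-\lambda$. At this point $S+\lambda e^u$ has a minimum with value zero. Since $\Delta_ue^u=-(R+2)e^u$ and $R\geq0$, we obtain there
\begin{align*}
0\leq\Delta_u(S+\lambda e^u)\leq-S-\lambda(R+2)e^u=(R+1)S<0,
\end{align*}
a contradiction. Hence $S\geq0$, and again $S>0$ by the strong maximum principle.
\end{proof}

\section{Stability with respect to invariant variations}\label{SectionStability}

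For a symmetric $2$-tensor $T$ on a $3$-dimensional Euclidean space, let $\Rm_T$ be the algebraic curvature tensor with Ricci tensor $T$. It depends linearly on $T$. Part (a) of the next lemma is due to Anderson-Chow \cite{AC}. We include a proof to make clear that $T$ need not have a sign.

\begin{lemma}\label{LemAC}
Let $T$ and $k$ be symmetric $2$-tensors in dimension three.
\begin{enumerate}
\item If $\tr T>0$, then $\Rm_T(k,k)\leq\frac{|T|^2}{\tr T}|k|^2$.
\item If $T\geq0$, then $2\Rm_T(k,k)\leq(\tr T)|k|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Diagonalize $k$, with eigenvalues $k_1,k_2,k_3$. Set $t=(T_{11},T_{22},T_{33})$, $\mathbf 1=(1,1,1)$, $p=(k_2k_3,k_1k_3,k_1k_2)$ and $e=\langle p,\mathbf 1\rangle$. The plane orthogonal to the $l$-th basis vector has sectional curvature $\frac12\tr T-t_l$. Hence $\Rm_T(k,k)=\langle t,\nu\rangle$ with $\nu=e\mathbf 1-2p$. As $2\nu_l=|k|^2-(\tr k-2k_l)^2$, part (b) follows.

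For (a), note that $\langle\mathbf 1,\nu\rangle=e$, so that
\begin{align*}
\tr T\cdot\Rm_T(k,k)=\langle t,\mathbf 1\rangle\langle t,\nu\rangle\leq\tfrac12\left(e+\sqrt3|\nu|\right)|t|^2.
\end{align*}
Since $|t|\leq|T|$ and $e\leq|k|^2$, it suffices to show that $3|\nu|^2\leq(2|k|^2-e)^2$. Using $|\nu|^2=4|p|^2-e^2$ we compute
\begin{align*}
\tfrac14\left((2|k|^2-e)^2-3|\nu|^2\right)=\sum_ik_i^2\prod_{j\neq i}(k_i-k_j).
\end{align*}
After reordering and possibly replacing $k$ by $-k$, we have $k_1\geq k_2\geq k_3$ and $k_2\geq0$. Then the first two summands have nonnegative sum and the third is nonnegative.
\end{proof}

\begin{proposition}\label{PropStable}
Let $(g,u)$ be as in section \ref{SectionCircle}. Then $Q(h)>0$ for all nonzero $S^1$-invariant $h\in H^1_u$.
\end{proposition}
\begin{proof}
Write $h=k+\alpha\otimes e^4+e^4\otimes\alpha+\phi\,e^4\otimes e^4$, where $k$, $\alpha$ and $\phi$ are a symmetric $2$-tensor, a $1$-form and a function on $N$. For vector fields $Z$ on $N$ we have $\nabla_Ze_4=0$, $\nabla_{e_4}Z=Z(w)e_4$ and $\nabla_{e_4}e_4=-\nabla w$. Together with \eqref{WarpedCurvature} this gives
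\begin{align*}
|\nabla h|^2&=|\bar\nabla k|^2+2|\bar\nabla\alpha|^2+|d\phi|^2+2|k(\nabla w,\cdot)-\phi\,dw|^2+2q|\alpha|^2+6\alpha(\nabla w)^2,\\
\Rm(h,h)&=\overline{\Rm}(k,k)+2\left\langle\bar\nabla^2w+dw\otimes dw,\ \alpha\otimes\alpha-\phi k\right\rangle.
\end{align*}
Therefore $Q(h)=\int(I_1+I_2)\,d\mu$, where
\begin{align*}
I_1&=|\bar\nabla k|^2-2\overline{\Rm}(k,k)+2|k(\nabla w,\cdot)|^2+|d\phi|^2+2q\phi^2+4\phi\langle\bar\nabla^2w,k\rangle,\\
I_2&=2|\bar\nabla\alpha|^2-4\bar\nabla^2w(\alpha,\alpha)+2q|\alpha|^2+2\alpha(\nabla w)^2.
\end{align*}

Suppose first that $h$ is smooth with compact support. By lemmas \ref{LemHardy} and \ref{LemPositive}, every compactly supported tensor $A$ on $N$ satisfies
\begin{align}
\int|\bar\nabla A|^2d\mu&\geq\int\left(\frac{2|\bar\nabla^2w|^2}v-2q\right)|A|^2d\mu,\label{HardyV}\\
\int|\bar\nabla A|^2d\mu&\geq\int\left(1+\frac{2|T|^2}S\right)|A|^2d\mu.\label{HardyS}
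\end{align}
Applying \eqref{HardyV} to $\phi$ and completing the square, we obtain
\begin{align*}
\int\left(|d\phi|^2+2q\phi^2+4\phi\langle\bar\nabla^2w,k\rangle\right)d\mu\geq-\int2v|k|^2d\mu=\int(2q-1)|k|^2d\mu.
\end{align*}
Since $\overline{\Rm}=\Rm_T+\Rm_{dw\otimes dw}$, lemma \ref{LemAC} gives $2\overline{\Rm}(k,k)\leq\big(\frac{2|T|^2}S+q\big)|k|^2$. Applying \eqref{HardyS} to $k$ thus yields
\begin{align*}
\int\left(|\bar\nabla k|^2-2\overline{\Rm}(k,k)\right)d\mu\geq\int(1-q)|k|^2d\mu.
\end{align*}
Adding the two estimates shows that $\int I_1\,d\mu\geq\int q|k|^2d\mu$. For $\alpha$ we add \eqref{HardyV} and \eqref{HardyS} to get
\begin{align*}
\int2|\bar\nabla\alpha|^2d\mu\geq\int\left(\frac{2|\bar\nabla^2w|^2}v+2v\right)|\alpha|^2d\mu\geq\int4|\bar\nabla^2w||\alpha|^2d\mu.
\end{align*}
Altogether,
\begin{align*}
Q(h)\geq\int q\left(|k|^2+2|\alpha|^2\right)d\mu.
\end{align*}
By density this holds for all invariant $h\in H^1_u$.

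At a zero of $q$ we have $\bar\Delta w=\frac12$ by \eqref{Reduced}, so $\bar\nabla^2w\neq0$. Hence $\{q=0\}$ is locally contained in a hypersurface and has measure zero. If $Q(h)\leq0$, it follows that $k=0$ and $\alpha=0$. Then $Q(h)=\int(|d\phi|^2+2q\phi^2)\,d\mu$, and so $\phi=0$ as well.
\end{proof}

\section{Counting the solitons asymptotic to thin cones}\label{SectionProofs}

Theorems \ref{ThmMain} and \ref{ThmThin} are consequences of the next lemma, which we prove at the end of the section.

\begin{lemma}\label{LemKey}
If the cones $\gamma_b$ are admissible, then there is $b_0>0$ such that for $b<b_0$ every element of $\M(X_0,\gamma_b)$ is strictly stable.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
By theorem \ref{ThmBC} (b) it suffices to prove part (b). Let $g_S$ be the round metric of radius $\frac12$, let $w_0=0$ and fix $b<b_0$. By lemma \ref{LemKey} and theorem \ref{ThmBC} (b), the set $\M(X_0,\gamma_b)$ is finite and
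\begin{align*}
\degexp(X_0)=\#\M(X_0,\gamma_b).
\end{align*}
By remark \ref{RemNW} it contains the soliton $p_0$ of section \ref{SectionODE} with $\sigma_1=2$ and $\sigma_2=1/b$. We show that there is no other element.

The group $G=SO(3)\times SO(2)$ acts on $X_0$ preserving $r$ and $\gamma_b$. So it acts by pullback on the finite set $\M(X_0,\gamma_b)$. This action is trivial, because every element of $G$ is an $n$-th power for every $n$. Thus, if $(g,u)$ represents any element, all elements of $G$ extend to isometries of $g$. By remark \ref{RemExtension} we obtain an isometric action which preserves $u$ and is standard on the end. It has cohomogeneity one and principal isotropy group $H=SO(2)\times\{1\}$.

As $M$ has one end, it is a vector bundle over the unique non-principal orbit $G/H'$. This orbit is a closed manifold homotopy equivalent to $M$, hence a circle. Since $SO(3)$ acts trivially on a circle and $H'/H$ is a $2$-sphere, $H'=SO(3)\times\{1\}$. Let $t$ be the distance from this orbit. The $r$-lines of the end are integral curves of $\nabla u$, so they are orthogonal to the orbits and are reparametrized normal geodesics. The isotropy representation of $G/H$ has two inequivalent irreducible summands. Hence
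\begin{align*}
g=dt^2+f_1^2(t)g_{S^2}+f_2^2(t)d\theta^2, \qquad u=u(t),
\end{align*}
where the coordinates on $S^2\times S^1$ agree with the given ones on the end. At $t=0$ we have $0\leq R=-3\ddot u(0)-2$. So $(g,u)$ is one of the solitons of section \ref{SectionODE}, and \eqref{Gauge} gives $\sigma_1=2$ and $\sigma_2=1/b$. By Theorem \ref{ThmODE}, the functions $f_1,f_2,\dot u$ are those of $p_0$. The function $r(t)$ is determined by $\dot u\dot r=-r/2$ and $r/t\to1$. Therefore the resulting isometry with $p_0$ is the identity near infinity. This proves that $\M(X_0,\gamma_b)=\{p_0\}$ and $\degexp(X_0)=1$.

Now consider $X_\pm$ with the cone $\gamma_b/\tau_\pm$. The warped product representative of $p_0$ is invariant under $\tau_\pm$ and descends to $X_\pm$. The quotient is strictly stable, since tensors lift. Conversely, any element of $\M(X_\pm,\gamma_b/\tau_\pm)$ lifts to $X_0$, and the lift is isometric to $p_0$ by a diffeomorphism $\chi$ which is the identity near infinity. The isometry $\chi\tau_\pm\chi^{-1}$ of $p_0$ agrees with $\tau_\pm$ near infinity and hence everywhere. So $\chi$ descends to $X_\pm$. Thus $\M(X_\pm,\gamma_b/\tau_\pm)$ consists of one strictly stable element, and $\degexp(X_\pm)=1$.
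\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmThin}]
For $b<b_0$, lemma \ref{LemKey} and theorem \ref{ThmBC} (b) give $\#\M(X_0,\gamma_b)=\degexp(X_0)=1$. The unique element is strictly stable. It is fixed by the rotations of $\theta$, so it is circle invariant, and proposition \ref{PropStatic} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemKey}]
Suppose that $b_j\to0$ and that $p_j\in\M(X_0,\gamma_{b_j})$ is not strictly stable. Then $p_j$ carries a nonzero compactly supported tensor $h$ with $Q(h)\leq\frac1j\int|h|^2d\mu$. Choose integers $n_j$ with $n_jb_j\to1$ and pull back by the covering $(x,\theta)\mapsto(x,n_j\theta)$ of $X_0$. This gives elements of $\M(X_0,\gamma_{n_jb_j})$. By theorem \ref{ThmBC} (a), after passing to a subsequence, they have representatives $(g_j,u_j)$ which satisfy \eqref{Gauge} uniformly for $k\leq2$ and converge in $C^2_{\mathrm{loc}}$ to a representative $(g,u)$ of an element of $\M(X_0,\gamma_1)$.

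The deck transformations form a group $\Gamma_j$ of isometries of $g_j$. By remark \ref{RemExtension}, it acts on $\{r>r_0\}$ by the rotations through multiples of $2\pi/n_j$. The lifted tensors, suitably scaled, are $\Gamma_j$-invariant compactly supported tensors $h_j$ with
\begin{align*}
\int|h_j|^2d\mu_j=1, \qquad Q_j(h_j)\leq\tfrac1j.
\end{align*}

Given an angle $\vartheta$, choose $\varphi_j\in\Gamma_j$ whose rotation angles converge to $\vartheta$. These isometries preserve each compact set $M\setminus\{r>r_1\}$ with $r_1>r_0$. Hence they subconverge in $C^1_{\mathrm{loc}}$ to an isometry $\varphi$ of $g$ which extends the rotation by $\vartheta$. Thus $(g,u)$ is circle invariant.

The curvatures of the $g_j$ are uniformly bounded, so $\int|\nabla h_j|^2d\mu_j\leq\Lambda$ for a constant $\Lambda$. For $U=e^{u_j/2}$ we have
\begin{align*}
-\frac{\Delta_{u_j}U}U=\tfrac14|\nabla u_j|^2+\tfrac12R_j+1.
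\end{align*}
By \eqref{Gauge}, $|\nabla u_j|\geq r/4$ outside a compact set independent of $j$. Lemma \ref{LemHardy} therefore gives
\begin{align}\label{Tight}
\int_{\{r>r_1\}}|h_j|^2d\mu_j\leq64\Lambda\,r_1^{-2}
\end{align}
for all large $r_1$ and all $j$. By Rellich's theorem a subsequence of $h_j$ converges weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$ to some $h\in H^1_u$. By \eqref{Tight}, $\int|h|^2d\mu=1$ and the curvature term of $Q_j(h_j)$ converges to that of $Q(h)$. The gradient term is lower semicontinuous, so $Q(h)\leq0$.

Finally, $\varphi_j^*h_j=h_j$ passes to the limit in $L^2_{\mathrm{loc}}$ and gives $\varphi^*h=h$. As $\vartheta$ was arbitrary, $h$ is $S^1$-invariant. This contradicts proposition \ref{PropStable}.
\end{proof}

\end{document}
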